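\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}

\title{Picard bundles and Debarre's conjecture on the genus of curves in abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an integral curve representing $c$ times the minimal class in a very general complex principally polarized abelian variety of dimension $n$ has arithmetic genus at most $cn+(c-1)^2$, as conjectured by Debarre. The bound follows from a Clifford-type inequality for line bundles on the curve which remain special when twisted by the points of the dual abelian variety.
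\end{abstract}

\maketitle

\section{Introduction}

Consider a complex principally polarized abelian variety (ppav) $(A,\Theta)$ of dimension $n\geq 2$, and let $\theta$ be the class of $\Theta$. If $A$ is very general, every curve $C\subset A$ has class
\begin{equation}\label{class}
[C]=c\,\frac{\theta^{n-1}}{(n-1)!}
\end{equation}
for some positive integer $c$. The Castelnuovo problem on $A$ asks how large the genus of $C$ can be. For $c=1$, Matsusaka's criterion (\cite{mat}) says that $A$ is the Jacobian of $C$, so the genus is $n$. For $c=2$, Welters (\cite{w}) showed that the genus is at most $2n+1$, the value attained by Abel-Prym curves. For $n=2$ the adjunction formula gives $c^2+1$. Debarre (\cite[\S 5]{d}) conjectured that in a generic ppav the genus is always at most $cn+(c-1)^2$, a formula which contains these three cases. In this paper we prove the conjecture for all $n$ and $c$.

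The only generality assumption we need is the following.
\begin{itemize}
\item[(H)] The Hodge classes in $H^2(A,\ZZ)$ and $H^4(A,\ZZ)$ are the integer multiples of $\theta$ and of $\theta^2/2$, respectively.
\end{itemize}
It holds for a very general ppav by Mattuck's theorem (\cite[\S 17.4]{bl}), and more generally whenever the Hodge group of $A$ is the full symplectic group.

\begin{thm}\label{main}
Let $(A,\Theta)$ be a ppav of dimension $n\geq 2$ satisfying {\rm (H)}, and let $C\subset A$ be an integral curve of class \eqref{class}. Then the arithmetic genus of $C$ satisfies
$$
p_a(C)\leq cn+(c-1)^2.
$$
Moreover, the inequality is strict if $n\geq 3$ and $c\geq 3$.
\end{thm}

In particular, for $n\geq3$ a curve of three times the minimal class has genus at most $3n+3$. We shall see that this value is attained in every dimension $n\geq 3$ on some ppav satisfying (H).

Theorem \ref{main} comes from a statement about special linear series on $C$, applied to the line bundle $\cO_C(\Theta)$. Unlike in Clifford's theorem, the bound involves neither the degree of the line bundle nor the genus of the curve.

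\begin{thm}\label{clifford}
Let $A$ and $C$ be as in Theorem \ref{main}, and let $F$ be a torsion-free sheaf of rank one on $C$. Denote by $h^i$ the dimension of $H^i(C,F\otimes\alpha)$ for general $\alpha\in\Pic^0(A)$. If $h^0$ and $h^1$ are both non-zero, then
$$
\sqrt{h^0}+\sqrt{h^1}\leq c.
$$
\end{thm}

Both theorems are proved by studying the Picard bundles of $C$, that is, the Fourier-Mukai transforms of rank one sheaves of large degree on $C$. They have first Chern class $-c\theta$. We show that a subsheaf with first Chern class $-b\theta$, where $b<c$, has rank at most $b^2$ (Theorem \ref{sub}). By Bogomolov's inequality, it is enough to see that an extremal subsheaf has positive $\ch_2$. If this failed, evaluation at many points of $C$ would produce a sheaf of very large rank which is almost flat. A vanishing theorem for this sheaf then contradicts the integrality of $C$.

For comparison, Debarre (\cite[Theorem 5.1]{d}) bounded the geometric genus by $(2cn-1)^2/(2n-2)$, and Pareschi and Popa (\cite[Theorem B]{pp}) improved this to $n\binom{c+1}{2}-c+1$. These bounds do not require (H), but the coefficient of $c^2$ in them grows linearly with $n$. Inequalities involving the Seshadri constant of $A$ can be found in \cite{a}. For $n=3$, Macr\`i and Schmidt (\cite{ms}) proved a stronger form of the conjecture. They also use the integrality of $\ch_2$, together with the generalized Bogomolov-Gieseker inequality on abelian threefolds.

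\section{The Picard bundles of a curve}

Throughout the paper $(A,\Theta)$ satisfies (H), the divisor $\Theta$ is symmetric, and $C\subset A$ is an integral curve of class \eqref{class}. For a coherent sheaf $G$ on $A$ we write
$$
c_1(G)=d(G)\,\theta,\qquad \ch_2(G)=s(G)\,\frac{\theta^2}{2}.
$$
Since $\ch_2=c_1^2/2-c_2$, condition (H) implies that $d(G)$ and $s(G)$ are \emph{integers}. If $G$ is torsion-free and non-zero we set
$$
\mu(G)=\frac{d(G)}{\rk G},\qquad \delta(G)=\frac{d(G)^2}{\rk G}-s(G).
$$
Stability always refers to the slope $\mu$, and $\mu_{\max}$, $\mu_{\min}$ are the extreme slopes of the Harder-Narasimhan filtration. Bogomolov's inequality (\cite[Theorem 7.3.1]{hl}) says that $\delta(G)\geq 0$ if $G$ is semistable. Note that
\begin{equation}\label{hull}
s(G)\leq s(G^{\vee\vee}),
\end{equation}
with equality if and only if $G^{\vee\vee}/G$ is supported in codimension at least $3$. In that case $G$, like every reflexive sheaf, is locally free outside a subset of codimension at least $3$.

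We identify $A$ with $\Pic^0(A)$ by means of the polarization, and denote by $P_x$ the line bundle corresponding to $x\in A$. Let $\Phi$ be the Fourier-Mukai transform defined by the Poincar\'e bundle, and let $\Phi^i$ be its cohomology sheaves. Multiplication by $m$ on $A$ is denoted by $m_A$. We shall use the following results of Mukai (\cite{mu}) and, for the last one, of Beauville (\cite{b}).

\begin{thm}\label{fm}
a) The functor $\Phi$ is an autoequivalence of $D^b(A)$, with $\Phi\circ\Phi\simeq(-1)_A^*[-n]$ and $\Phi(\cO_x)=P_x$.

b) For $m\geq1$, $W_m:=\Phi(\cO_A(m\Theta))$ is a vector bundle, and $m_A^*W_m$ is a direct sum of copies of $\cO_A(-m\Theta)$.

c) On Chern characters, $\Phi$ sends $\theta^k/k!$ to $(-1)^{n-k}\theta^{n-k}/(n-k)!$.
\end{thm}

By b), the bundle $W_m$ is semistable of slope $-1/m$. The projection formula gives, for every coherent sheaf $G$,
\begin{equation}\label{exchange}
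H^i(A,G\otimes W_m)\simeq H^i(A,\Phi(G)\otimes\cO_A(m\Theta)).
\end{equation}
The next lemma is a version of an argument of Hacon (\cite{h}).

\begin{lem}\label{wit}
For every coherent sheaf $G$ on $A$ there is an integer $m\geq1$ with the following property. If $H^i(A,G\otimes W_m)=0$ for all $i<n$, then $G\simeq\Phi(N)$ for a coherent sheaf $N$.
\end{lem}

\begin{proof}
Choose $m$ such that all the sheaves $\Phi^i(G)\otimes\cO_A(m\Theta)$ are globally generated and have no higher cohomology. By \eqref{exchange}, their spaces of sections are the groups $H^i(A,G\otimes W_m)$. Thus the hypothesis gives $\Phi^i(G)=0$ for $i\neq n$, and we take $N=(-1)_A^*\Phi^n(G)$.
\end{proof}

Let $F$ be a torsion-free sheaf of rank one on $C$, viewed as a sheaf on $A$. By Theorem \ref{fm} c),
\begin{equation}\label{chern}
\ch\Phi(F)=\chi(F)-c\,\theta.
\end{equation}
The sheaf $F^D:=\mathcal{H}om(F,\omega_C)$ is again torsion-free of rank one. Duality for the projection $C\times A\ra A$ identifies the derived dual of $\Phi(F)$ with $(-1)_A^*\Phi(F^D)[1]$, hence
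\begin{equation}\label{dual}
\Phi^1(F)^\vee\simeq(-1)_A^*\Phi^0(F^D).
\end{equation}

If $H^1(C,F\otimes P_x)=0$ for all $x\in A$, then $V=\Phi(F)$ is a vector bundle, which we call a \emph{Picard bundle} of $C$. Let $Z$ be a reduced divisor contained in the smooth locus of $C$, defined by a section of a sufficiently high power of an ample line bundle. Then $H^0(C,F(-Z)\otimes P_x)=0$ for all $x$, and evaluation at $Z$ gives an exact sequence of vector bundles
\begin{equation}\label{eval}
0\lra V\lra H_Z\lra Q_Z\lra0,\qquad H_Z:=\bigoplus_{x\in Z}P_x,\quad Q_Z:=\Phi^1(F(-Z)).
\end{equation}
On Jacobians, sequences of this kind are the classical tool for studying the positivity and the stability of Picard bundles (see \cite{fl}, \cite{el}).

\begin{lem}\label{negative}
Every non-zero subsheaf $S$ of a Picard bundle $V$ satisfies $d(S)\leq-1$.
\end{lem}

\begin{proof}
Let $r=\rk S$. There are $x_1,\ldots,x_r\in Z$ such that the projection $S\ra\bigoplus_{i}P_{x_i}$ is generically an isomorphism. Its determinant shows that $d(S)\leq0$. If $d(S)=0$ the determinant vanishes nowhere, so $S^{\vee\vee}\simeq\bigoplus_i P_{x_i}$. Since $S^{\vee\vee}\subset V$, we get $\Hom(\cO_{x_1},F)=\Hom(P_{x_1},V)\neq0$. This is impossible because $F$ is torsion-free on $C$.
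\end{proof}

\begin{lem}\label{quotient}
a) We have $H^i(A,Q_Z\otimes W_m)=0$ for $i\leq n-2$ and all $m\geq 1$.

b) Given an integer $M\geq2$, one can choose $Z$ such that $\mu_{\max}(Q_Z)\leq1/M$.
\end{lem}

\begin{proof}
Since $Q_Z=\Phi(F(-Z))[1]$, the complex $\Phi(Q_Z)$ is a sheaf placed in degree $n-1$. So a) follows from \eqref{exchange}.

For b), set $G=F^D(Z)$. The line bundle $\cO_A(M\Theta)$ is globally generated. Let $\mathcal K$ be the kernel of its evaluation map. For $Z$ large, $H^1(C,\mathcal K\otimes G(-M\Theta))=0$, so the multiplication map
$$
H^0(A,\cO_A(M\Theta))\otimes H^0(C,G(-M\Theta))\lra H^0(C,G)
$$
is surjective. This map is the fibre at $0$ of a morphism of vector bundles
$$
W_M\otimes H^0(C,G(-M\Theta))\lra\Phi(G),
$$
which is therefore generically surjective. As $W_M$ is semistable, $\mu_{\min}(\Phi(G))\geq-1/M$. We conclude by \eqref{dual}.
\end{proof}

\section{Stable sheaves with small discriminant}

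In this section we prove the vanishing statement needed in \S 4. It is essential that the constant $\eta$ below does not depend on the rank.

\begin{prop}\label{flat}
For every $m\geq1$ there is a number $0<\eta<1$, depending only on $(A,\Theta)$ and $m$, such that every stable reflexive sheaf $E$ on $A$ with $\delta(E)\leq\eta$ has the following properties.

a) $E$ is locally free.

b) If $\mu(E)\leq\frac{1}{2m}$, then $H^i(A,E\otimes W_m)=0$ for $i<n$.

c) If $\delta(E)=0$, then $\ch(E)=\rk(E)\,e^{\mu(E)\theta}$.
\end{prop}

The proof follows the pattern of the small energy regularity theorems for Yang-Mills fields, which go back to Uhlenbeck and rest on the monotonicity formula of Price (see \cite{p}, \cite{n}, \cite{tt}). We give the details, since the constants have to be independent both of the rank and of the singular set. We will use three known results. They are due to Bando and Siu (\cite[Theorem 3]{bs}), to Fefferman and Phong (\cite{f}, see also \cite{cf}), and to Ohsawa and Takegoshi (see \cite{o} for vector bundles), respectively.

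\begin{thm}\label{BS}
A stable reflexive sheaf on a compact K\"ahler manifold carries, on the open set where it is locally free, a smooth Hermite-Einstein metric with square-integrable curvature.
\end{thm}

\begin{thm}\label{FP}
Let $n\geq2$ and let $v\geq0$ be a function on $\RR^{2n}$ such that $\int_{B_\rho}v^2\leq \epsilon^2\rho^{2n-4}$ for all $\rho>0$ and all balls $B_\rho$ of radius $\rho$. Then $\int v\varphi^2\leq K_n\epsilon\int|\nabla\varphi|^2$ for every compactly supported Lipschitz function $\varphi$, where $K_n$ depends only on $n$.
\end{thm}

\begin{thm}\label{OT}
Let $E$ be a Nakano semipositive Hermitian holomorphic bundle on a bounded pseudoconvex domain $\Omega\subset\CC^n$. Every unit vector in a fibre of $E$ is the value of a holomorphic section on $\Omega$ whose $L^2$ norm is bounded in terms of $n$ and the diameter of $\Omega$.
\end{thm}

Let $\omega$ be the translation invariant K\"ahler form representing $\theta$. Functions on $A$ are integrated against $\omega^n/n!$, which has total mass $1$. Let $0<\eta<1$, and let $E$ be stable and reflexive with $\delta(E)\leq\eta$. Denote by $\Sigma$ the set where $E$ is not locally free, which has complex codimension at least $3$, and put $U=A\setminus\Sigma$. Let $h$ be the metric of Theorem \ref{BS} and let $R$ be its curvature multiplied by $i/2\pi$. The Einstein condition reads
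$$
R=\nu\,\omega\cdot\mathrm{id}+R_0,\qquad R_0\wedge\omega^{n-1}=0,
$$
with $\nu$ constant. In linear coordinates such that $\omega=i\sum dz_j\wedge d\bar z_j$, we write
$$
R_0=i\sum_{j,k}R_{jk}\,dz_j\wedge d\bar z_k,\qquad R_{jk}^*=R_{kj},\qquad\sum_jR_{jj}=0.
$$
We set $|R_0|^2=\sum|R_{jk}|^2$, where endomorphisms are measured with the Hilbert-Schmidt norm. In the next two lemmas, $K$ stands for constants depending only on $(A,\Theta)$. We fix $\rho_0>0$ such that coordinate balls of radius $2\rho_0$ embed in $A$.

\begin{lem}\label{energy}
We have $\nu=\mu(E)$ and $\int_A|R_0|^2=n(n-1)\,\delta(E)$. Moreover, for every ball $B_\rho\subset A$ of radius $\rho\leq\rho_0$,
$$
\int_{B_\rho}|R_0|^2\leq K\eta\,\rho^{2n-4}.
$$
\end{lem}

\begin{proof}
The forms $\tr R$ and $\tr(R\wedge R)$ are closed on $U$ and have integrable coefficients. Their differentials on $A$ are flat currents of dimension at least $2n-5$ supported on $\Sigma$, which has real dimension at most $2n-6$. Hence they vanish, by Federer's support theorem (\cite[4.1.18, 4.1.20]{fe}). The restriction $H^k(A,\RR)\ra H^k(U,\RR)$ is injective for $k\leq4$, so these two closed currents represent $c_1(E)$ and $2\ch_2(E)$. It follows that $\nu=\mu(E)$, and that $\Psi:=-\tr(R_0\wedge R_0)$ is a closed current of class $\delta(E)\theta^2$.

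For $j<k$, the coefficient of $(i\,dz_j\wedge d\bar z_j)\wedge(i\,dz_k\wedge d\bar z_k)$ in $\Psi$ is
$$
\psi_{jk}=2|R_{jk}|^2-2\tr(R_{jj}R_{kk}).
$$
Using $\sum R_{jj}=0$ we obtain
\begin{equation}\label{psi}
\sum_{j<k}\psi_{jk}=|R_0|^2,\qquad \sum_{k>1}\psi_{1k}=2\sum_{k\geq1}|R_{1k}|^2\geq0.
\end{equation}
The first identity gives $\int|R_0|^2=\int\Psi\wedge\omega^{n-2}/(n-2)!=n(n-1)\delta(E)$. This also proves the last assertion if $n=2$.

Suppose $n\geq3$ and centre the coordinates at the centre of the ball. Let $\phi$ be a smooth non-increasing function, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $0<\tau\leq\rho_0^2$ put $t=|z|^2/\tau$ and $f=-\tau\int_t^\infty\phi$, a smooth function of $z$ with compact support. At a given point, choose the unitary coordinates so that the point lies on the first axis. There $i\partial\bar\partial f=\phi(t)\omega+t\phi'(t)\,i\,dz_1\wedge d\bar z_1$. By \eqref{psi}, and since $\phi'\leq 0$, the density of $\Psi\wedge i\partial\bar\partial f\wedge\omega^{n-3}/(n-3)!$ is
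$$
(n-2)\phi(t)|R_0|^2+t\phi'(t)\sum_{1<j<k}\psi_{jk}\ \geq\ \big((n-2)\phi(t)+t\phi'(t)\big)|R_0|^2.
$$
The left hand side has integral zero, because $\Psi$ is closed. Therefore the function $I(\tau)=\tau^{2-n}\int\phi(|z|^2/\tau)|R_0|^2$ satisfies
$$
I'(\tau)=-\tau^{1-n}\int\big((n-2)\phi(t)+t\phi'(t)\big)|R_0|^2\geq0.
$$
Hence $\rho^{4-2n}\int_{B_\rho}|R_0|^2\leq I(\rho^2)\leq I(\rho_0^2)\leq K\eta$.
\end{proof}

\begin{lem}\label{sup}
If $\eta$ is smaller than a constant depending only on $(A,\Theta)$, then $|R_0|\leq K\sqrt\eta$ on $U$.
\end{lem}

\begin{proof}
The $\End(E)$-valued form $R_0$ is closed by the Bianchi identity, and coclosed because it is also primitive. The metric of $A$ is flat and the scalar part of $R$ acts trivially on $\End(E)$. So the Weitzenb\"ock formula expresses $\nabla^*\nabla R_0$ as a universal linear combination of commutators of the $R_{jk}$. In any rank $|[X,Y]|\leq2|X||Y|$, hence $|\nabla^*\nabla R_0|\leq K|R_0|^2$. Set $u=(|R_0|^2+\eta)^{1/2}$. Computing $\Delta u^2$ and using $|\nabla u|\leq|\nabla R_0|$, we find
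\begin{equation}\label{bochner}
-\Delta u\leq Ku^2\quad\text{on }U.
\end{equation}
By Lemma \ref{energy} we have $\|u\|_{L^2}\leq K\sqrt\eta$ and $\int_{B_\rho}u^2\leq K\eta\rho^{2n-4}$ for $\rho\leq\rho_0$. Theorem \ref{FP} and a partition of unity give, for every Lipschitz function $\varphi$ on $A$,
\begin{equation}\label{form}
\int u\varphi^2\leq K\sqrt\eta\int\big(|\nabla\varphi|^2+\varphi^2\big).
\end{equation}

The $\rho$-neighbourhood of $\Sigma$ has volume $O(\rho^6)$. Thus there are smooth functions $0\leq\chi_k\leq1$, compactly supported in $U$ and equal to $1$ outside the $(1/k)$-neighbourhood of $\Sigma$, such that
\begin{equation}\label{cut}
\int|\nabla\chi_k|^5\lra0,\qquad\int|\Delta\chi_k|^2\lra0.
\end{equation}

Suppose that $u\in L^p$ for some $p\geq2$. For $\lambda>0$ put
$$
\gamma(t)=t^{3/5}\min(t,\lambda)^{p/2-3/5},\qquad w=\gamma(u).
$$
On each of the intervals $t<\lambda$ and $t>\lambda$ one checks that $(\gamma^2/t)'\geq(\gamma')^2/p$ and $\gamma/t\leq2\gamma'$. We multiply \eqref{bochner} by $\chi_k^2w^2/u$ and integrate by parts, which gives
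$$
\frac1p\int\chi_k^2|\nabla w|^2\leq K\int u(\chi_kw)^2+4\int\chi_kw\,|\nabla\chi_k||\nabla w|.
$$
By the Cauchy-Schwarz inequality,
$$
\int|\nabla(\chi_kw)|^2\leq K_p\int u(\chi_kw)^2+K_p\int w^2|\nabla\chi_k|^2,
$$
where $K_p$ denotes constants depending only on $(A,\Theta)$ and $p$. We apply \eqref{form} to the first term on the right. If $\eta$ is small in terms of $(A,\Theta)$ and $p$, the resulting gradient term can be absorbed on the left. The Sobolev inequality then yields
$$
\|\chi_kw\|^2_{L^{2n/(n-1)}}\leq K_p\int w^2+K_p\int w^2|\nabla\chi_k|^2.
$$
The last integral is at most $\lambda^{p-6/5}(\int u^2)^{3/5}(\int|\nabla\chi_k|^5)^{2/5}$, which tends to $0$ by \eqref{cut}. Letting $k\ra\infty$ and then $\lambda\ra\infty$, we obtain
$$
\|u\|_{L^{pn/(n-1)}}\leq K_p\|u\|_{L^p}.
$$
Starting from $p=2$, after a number of steps depending only on $n$ we reach an exponent $p>2n$ with $\|u\|_{L^p}\leq K\sqrt\eta$.

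By \eqref{cut}, the inequality \eqref{bochner} holds on all of $A$ in the sense of distributions. Let $\Gamma$ be the Green function of $A$, normalized to be non-negative. Then $u\leq\int u+K\,\Gamma*u^2$. The function $\Gamma$ lies in $L^q$ for $q<n/(n-1)$, and $p/2>n$. So H\"older's inequality gives $u\leq K\sqrt\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
We take $\eta$ small enough for Lemma \ref{sup} to apply.

a) In this step the constants may depend on $E$. Suppose that $y\in\Sigma$. Let $B$ be a coordinate ball centred at $y$ on which $\det E$ has a frame $\sigma$, and let $B'$ be the concentric ball of half the radius. The curvature of $h$ is bounded. Hence, for $\kappa$ large, $he^{-\kappa|z|^2}$ is Nakano semipositive and $he^{\kappa|z|^2}$ is Griffiths seminegative on $B\setminus\Sigma$. If $\xi$ is a holomorphic section of $E$ on $B$, the function $|\xi|^2e^{\kappa|z|^2}$ is then plurisubharmonic on $B\setminus\Sigma$. It extends plurisubharmonically to $B$, since $\Sigma$ has codimension at least $2$. Therefore $|\xi|$ is bounded on $B'\setminus\Sigma$ by a constant times its $L^2$ norm on $B$. The same argument, applied to $\det E$ and its dual, shows that $|\sigma|$ and $|\sigma|^{-1}$ are bounded on $B'\setminus\Sigma$.

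Let $y'\in B'\setminus\Sigma$. Choose a hypersurface $D\subset B$ containing $\Sigma\cap B$ but not $y'$. Theorem \ref{OT}, applied on $B\setminus D$, provides sections $\xi_1,\ldots,\xi_r$ forming an orthonormal basis at $y'$, with $L^2$ norms bounded independently of $y'$. They extend across $D\setminus\Sigma$ because they are square-integrable, and then across $\Sigma$ because $E$ is reflexive. Write $\xi_1\wedge\cdots\wedge\xi_r=f\sigma$. The holomorphic function $f$ is bounded on $B'$ and $|f(y')|$ is bounded away from zero, both independently of $y'$. By the Cauchy estimates, $f(y)\neq0$ if $y'$ is close enough to $y$. So near $y$ the map $\cO^r\ra E$ is an isomorphism outside $\Sigma$, and hence everywhere, by reflexivity. This contradicts $y\in\Sigma$. Thus $\Sigma$ is empty and $h$ is a smooth metric on $A$.

b) The bundle $m_A^*E\otimes\cO_A(-m\Theta)$ has a metric with normalized curvature
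$$
(m^2\mu(E)-m)\,\omega\cdot\mathrm{id}+m_A^*R_0.
$$
Here $m^2\mu(E)-m\leq-m/2$ and $|m_A^*R_0|\leq Km^2\sqrt\eta$. If $\eta$ is small in terms of $(A,\Theta)$ and $m$, the dual bundle is Nakano positive. By Nakano's vanishing theorem and Serre duality, $m_A^*E\otimes\cO_A(-m\Theta)$ has no cohomology in degrees $i<n$. The same holds for $m_A^*(E\otimes W_m)$ by Theorem \ref{fm} b), and the cohomology of $E\otimes W_m$ is a direct summand of that of its pull-back.

c) If $\delta(E)=0$, then $R=\mu(E)\,\omega\cdot\mathrm{id}$ by Lemma \ref{energy}.
\end{proof}

\section{Subsheaves of a Picard bundle}

Let $V=\Phi(F)$ be a Picard bundle of $C$. The following proposition is the place where we use that $F$ has rank one on an integral curve.

\begin{prop}\label{positive}
Let $0\ra S\ra V\ra T\ra0$ be an exact sequence of non-zero torsion-free sheaves with $\mu_{\max}(T)<0$. Then $s(S)\geq1$.
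\end{prop}

\begin{proof}
Suppose that $s(S)\leq0$, and put $b=-d(S)\geq1$. Let $m$ be the integer given by Lemma \ref{wit} for the sheaf $T^{\vee\vee}$, and let $\eta$ be given by Proposition \ref{flat} for this $m$. Fix an integer $M\geq2m$ with $b/M\leq\eta$, and choose $Z$ as in Lemma \ref{quotient} b).

By \eqref{eval}, the sheaf $H_Z/S$ is an extension of $Q_Z$ by $T$. This extension splits locally, since $Q_Z$ is locally free. So $H_Z/S$ is torsion-free, and $E:=(H_Z/S)^{\vee\vee}$ fits in an exact sequence
\begin{equation}\label{E}
0\lra T^{\vee\vee}\lra E\lra Q_Z\lra0.
\end{equation}
It follows that $\mu_{\max}(E)\leq1/M$. Since $H_Z$ is semistable of slope $0$ and $H_Z\ra E$ is generically surjective, we also have $\mu_{\min}(E)\geq0$. Moreover $d(E)=b$, and $s(E)\geq-s(S)\geq0$ by \eqref{hull}.

We refine the Harder-Narasimhan filtration to a filtration $0=E_0\subset E_1\subset\cdots\subset E_l=E$ whose quotients $G_j=E_j/E_{j-1}$ are torsion-free and stable. Then $0\leq\mu(G_j)\leq1/M$, and so $0\leq d(G_j)\leq b$. Bogomolov's inequality for $G_j^{\vee\vee}$ gives
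$$
s(G_j)\leq s(G_j^{\vee\vee})\leq d(G_j)\,\mu(G_j)\leq\frac bM\leq\eta<1.
$$
The first two terms are integers, and $\sum_js(G_j)=s(E)\geq0$. Hence
$$
s(G_j)=s(G_j^{\vee\vee})=0,\qquad\delta(G_j)\leq\eta
$$
for all $j$. In particular, each $G_j$ is locally free outside a subset of codimension at least $3$.

We claim that all the $G_j$ are locally free. Assume that $E/E_{j-1}$ is reflexive, which is true for $j=1$. Its saturated subsheaf $G_j$ is reflexive, hence locally free by Proposition \ref{flat} a). The quotient $E/E_j$ is an iterated extension of $G_{j+1},\ldots,G_l$, so it is locally free at the points of codimension at most $2$. At a point of codimension at least $3$, the sheaf $G_j$ has depth at least $3$ and $E/E_{j-1}$ has depth at least $2$, so $E/E_j$ has depth at least $2$. Thus $E/E_j$ is reflexive, and the claim follows by induction.

Now Proposition \ref{flat} b) applies to every $G_j$, and gives $H^i(A,E\otimes W_m)=0$ for $i<n$. From \eqref{E} and Lemma \ref{quotient} a) we deduce that
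$$
H^i(A,T^{\vee\vee}\otimes W_m)=0\quad\text{for }i<n.
$$
By the choice of $m$, there is a coherent sheaf $N$ with $T^{\vee\vee}\simeq\Phi(N)$. Since $\Phi$ is an equivalence, the non-zero map $V\ra T^{\vee\vee}$, whose kernel is $S$, is the transform of a morphism of sheaves $f:F\ra N$.

The functor $\Phi^0$ is left exact and $S\neq0$, so $f$ is not injective. As $F$ is torsion-free of rank one on the integral curve $C$, the image $N_0$ of $f$ has finite length. Therefore $V\ra T^{\vee\vee}$ factors through $\Phi(N_0)$, which is an iterated extension of line bundles $P_x$. Such a bundle has no non-zero map to $T^{\vee\vee}$, because $\mu_{\max}(T)<0$. This is a contradiction.
\end{proof}

\begin{thm}\label{sub}
Let $S$ be a non-zero subsheaf of a Picard bundle $V$ of $C$, with $c_1(S)=-b\theta$ and $b<c$. Then $\rk S\leq b^2$. The inequality is strict if $n\geq3$ and $b\geq2$.
\end{thm}

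\begin{proof}
By Lemma \ref{negative} we have $b\geq1$, and we argue by induction on $b$. We may assume that $r=\rk S$ is maximal among the subsheaves of $V$ with first Chern class $-b\theta$, and that $r\geq b^2$. We have to prove that $r=b^2$, and that $n=2$ or $b=1$.

By the induction hypothesis, every subsheaf $S'\subset V$ with $d(S')>-b$ has rank smaller than $r$. So passing to the saturation does not change $d(S)$, and we may assume that $T=V/S$ is torsion-free. Then $S$ is reflexive, and $T\neq0$ because $b<c$. By the same observation and the maximality of $r$, every subsheaf $S'\subset V$ of rank greater than $r$ has $d(S')<-b$. Applied to the preimages of the subsheaves of $T$, this shows that $\mu_{\max}(T)<0$. Hence $s(S)\geq1$ by Proposition \ref{positive}.

Next we check that $S$ is stable. Let $S'\subset S$ have rank $0<r'<r$, and put $b'=-d(S')\geq1$. If $b'\geq b$, clearly $\mu(S')<\mu(S)$. If $b'<b$, then $r'\leq(b')^2$ by induction, so
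$$
\mu(S')\leq-\frac1{b'}<-\frac1b\leq-\frac br=\mu(S).
$$
Bogomolov's inequality now gives
$$
1\leq s(S)\leq\frac{b^2}{r}\leq1.
$$
Thus $r=b^2$ and $\delta(S)=0$. By Proposition \ref{flat} c) we have $\ch(S)=b^2e^{-\theta/b}$, so $\chi(S)=(-1)^nb^{2-n}$. This is an integer only if $n=2$ or $b=1$.
\end{proof}

\section{The genus of a curve in an abelian variety}

\begin{proof}[Proof of Theorem \ref{clifford}]
Set $S_0=\Phi^0(F)$ and $S_1=\Phi^0(F^D)$. By generic base change and \eqref{dual}, these sheaves have ranks $h^0$ and $h^1$. For $Z$ large they are subsheaves of the Picard bundles $\Phi(F(Z))$ and $\Phi(F^D(Z))$. Put $b_i=-d(S_i)$. By Lemma \ref{negative}, $b_0$ and $b_1$ are positive.

By \eqref{chern} we have $d(\Phi^1(F))=c-b_0$. By \eqref{dual}, the quotient of $\Phi^1(F)$ by its torsion has first Chern class $b_1\theta$. The first Chern class of a torsion sheaf is effective, hence
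\begin{equation}\label{sum}
b_0+b_1\leq c.
\end{equation}
In particular $b_i<c$, and Theorem \ref{sub} gives $h^i\leq b_i^2$ for $i=0,1$. The theorem follows from \eqref{sum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $F=\cO_C(\Theta)$, which has degree $cn$. A general translate of $\Theta$ does not contain $C$, so $h^0\geq1$. By Riemann-Roch,
$$
p_a(C)=cn+1-h^0+h^1\leq cn+h^1.
$$
If $h^1=0$ we are done. Otherwise, with the notation of the previous proof, $h^1\leq b_1^2\leq(c-1)^2$. Equality would mean that $b_1=c-1$ and $\rk S_1=b_1^2$. Theorem \ref{sub} excludes this when $n\geq3$ and $c\geq3$.
\end{proof}

These results can be restated for Prym-Tyurin varieties. Suppose that $A$ is an abelian subvariety of the Jacobian of a smooth curve $X$, and that the canonical polarization of $JX$ restricts to $e\theta$. The dual of the inclusion defines the Abel-Prym map $\pi:X\ra A$, and $\pi_*[X]$ is $e$ times the minimal class by Welters' criterion (\cite[12.2.2]{bl}).

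\begin{cor}
In this situation, assume that $A$ satisfies {\rm (H)} and that $\pi$ is birational onto its image. Then $g(X)\leq en+(e-1)^2$. Moreover, the theta divisor of $JX$ has multiplicity at most $e^2/4$ at the general point of any translate of $A$.
\end{cor}

\begin{proof}
The first assertion is Theorem \ref{main} for the curve $\pi(X)$. For the second, apply Theorem \ref{clifford} to $F=\pi_*L$, where $L$ is a line bundle of degree $g(X)-1$ on $X$. Here $h^0=h^1$, and by Riemann's singularity theorem this number is the multiplicity of the theta divisor at the general point of $L+A$.
\end{proof}

The following curves, which belong to the families studied by Kanev (\cite{k}), show how close Theorem \ref{main} is to being optimal under the hypothesis (H). Let $n\geq3$, and let $Y\ra\PP^1$ be a very general simply branched covering of degree $c+2$ and genus $n$. The curve $Y$ is not hyperelliptic, so its symmetric square embeds in $JY$. It specializes to a very general hyperelliptic curve, so the Hodge group of $JY$ is the full symplectic group and (H) holds. Let $X$ be the normalization of the curve of unordered pairs contained in a fibre. It is irreducible, since the monodromy group of the covering is the symmetric group. The sum of the pairs containing a point $y$ is $cy$ plus a fibre. Hence the composition $JY\ra JX\ra JY$ is multiplication by $c$, and the image of $X$ in $JY$ has $c$ times the minimal class. The map $X\ra\PP^1$ has degree $\binom{c+2}{2}$, with $c$ simple ramification points over each of the $2n+2c+2$ branch points. By the Hurwitz formula,
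$$
g(X)=cn+\binom c2.
$$
Thus the term $cn$ in Theorem \ref{main} cannot be lowered, and the term $(c-1)^2$ is within a factor $2$ of the best possible. For $c=3$ we get $g(X)=3n+3$, which is exactly the bound given by the strict inequality.

\begin{rem}
We do not know whether $cn+\binom c2$ is the maximal genus on ppav's satisfying (H) when $n$ is large with respect to $c$. The results above prove this for $c\leq3$. The general case would follow from replacing $b^2$ by $\binom{b+1}{2}$ in Theorem \ref{sub}.
\end{rem}

\end{document}
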